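\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{geometry}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
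\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Conifold transitions and toric mirror symmetry]{Conifold transitions, toric mirror symmetry\\ and intersection spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morrison conjectured that mirror symmetry turns a conifold transition of Calabi-Yau threefolds into a transition in the opposite direction. We prove this whenever the conifold is a general Batyrev-Borisov complete intersection whose divisor classes come from the ambient toric variety. The mirror of the small resolution degenerates to a threefold with nodes and cyclic quotients of nodes, and this threefold has a projective crepant resolution exactly when the original conifold is smoothable. The resolution is then mirror to the smoothing: the Hodge numbers are exchanged, and its periods compute the genus zero Gromov-Witten invariants. For hypersurfaces, the mirror transition is a conifold transition with the same number of nodes, and the intersection homology of each conifold mirrors the intersection space homology of the other. In particular, all $30241$ families of Batyrev-Kreuzer and all Calabi-Yau threefold complete intersections in Grassmannians have smooth projective mirrors. We confirm the conjectured equations of the mirrors for Grassmannians, and show that those of Batyrev-Kreuzer need a correction in general.
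\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

String theories on topologically different Calabi-Yau threefolds can be joined by \emph{conifold transitions}. In such a transition a threefold $X$ degenerates to a variety $\oX$ with $k$ nodes, the conifold, which is then resolved by a small projective morphism $\hX\to\oX$. The two sides are recorded by two homology theories of $\oX$. Intersection homology sees the resolution and is adapted to type IIA string theory. Banagl's intersection space homology \cite{Ba} sees the smoothing and is adapted to type IIB.

Mirror symmetry exchanges the two types, and Morrison \cite{Mor} conjectured that it exchanges resolutions and smoothings as well. If $Y$ is a mirror of $\hX$, then $Y$ should degenerate to a singular variety $\oY$, a resolution $\hY$ of which is a mirror of $X$:
\[
\begin{array}{ccccc}
X&\rightsquigarrow&\oX&\longleftarrow&\hX\\[2pt]
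\hY&\longrightarrow&\oY&\text{\reflectbox{$\rightsquigarrow$}}&Y .
\end{array}
\]
In the sharpest form of the conjecture, $\oY$ again has $k$ nodes. Davies \cite{Da1} later found examples in which one gets instead cyclic quotients of nodes, called \emph{hyperconifolds}. Morrison's conjecture is the reason for regarding intersection spaces as the mirror of intersection homology, and it guided the construction of the intersection space complex by Banagl, Budur and Maxim \cite{BBM}.

The conjecture is also a principal source of candidate mirrors outside toric geometry. One degenerates $X$ to a nodal complete intersection $\oX$ in a toric variety, takes the Batyrev-Borisov mirror $Y$ of $\hX$, and specializes the coefficients of its equations. This was proposed by Batyrev, Ciocan-Fontanine, Kim and van Straten \cite{BCKS1,BCKS2} for complete intersections in Grassmannians and flag manifolds, and by Batyrev \cite{Bat2} for Fano manifolds with a small toric degeneration. Batyrev and Kreuzer \cite{BK} applied it to $30241$ families of smoothable nodal hypersurfaces. Further cases appear in \cite{Ka,Mi}. The specialized equations are degenerate, so the usual toric methods give neither the singularities nor the Hodge numbers. Batyrev and Kreuzer point out that their argument does not find all singular points, and that a projective resolution requires relations among the vanishing cycles. To our knowledge these questions have been settled only in individual examples, see for instance \cite{Fre}.

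In this paper we prove Morrison's conjecture for all nodal Batyrev-Borisov complete intersections $\oX$ whose divisor classes are toric (Theorem \ref{main}). The ambient variety may be any projective crepant partial resolution of a Gorenstein toric Fano variety. We show that $Y$ degenerates to a threefold $\oY$ whose only singularities are hyperconifold points, with orders adding up to $k$. If $\oX$ is a hypersurface, they are $k$ nodes. The mirror isomorphism takes the vanishing cycles of $Y$ to the exceptional curves of $\hX$. Consequently $\oY$ has a projective crepant resolution $\hY$ if and only if $\oX$ has a smoothing $X$. In that case $\hY$ has the Hodge numbers of a mirror of $X$, and its rational variation of Hodge structure is the one defined by the quantum cohomology and the Gamma class of $X$.

Our second result concerns explicit equations. The locus where $Y$ degenerates is linear in the flat coordinates, as Morrison expected, whereas \cite{BCKS1,BCKS2,BK} impose binomial equations on the coefficients. We give a criterion for the two to agree (Proposition \ref{binomial}). It holds for Grassmannians and flag manifolds. On the other hand, for one of the polytopes of \cite{BK} we show that the binomial equations produce too few nodes (Example \ref{counter}).

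Thirdly, we return to intersection spaces. In \cite{Ba}, mirror identities between the Betti numbers of intersection homology and of intersection spaces are derived for conifolds lying in mirrored transitions. Corollary \ref{HI} provides a conifold $\oY$ satisfying these identities for every hypersurface $\oX$ as above, even if $\oX$ is not smoothable.

The proof has two parts. We first let $Y$ tend to a union of toric strata, as in Gross \cite{Gr}, and show that near this limit singularities can only arise in finitely many explicit local models. The hypersurface model is a perturbation of the one in \cite{BK}. It is not evident that all the models can be singular at once, since the number of conditions may far exceed the number of moduli. We prove this by identifying each vanishing cycle from the leading term of its period. For that step we use the toric mirror theorem in the form given by Iritani \cite{Ir}. The behavior of quantum cohomology under a conifold transition is due to Li and Ruan \cite{LR}, see also \cite{IX,LLW}. In the tropical setting, Casta\~no-Bernard and Matessi \cite{CM} compared the obstructions to smoothing and to resolving, and Mak and Ruddat \cite{MR} found lens spaces mirror to curves counted with multiplicity. Our vanishing cycles are algebraic counterparts of the latter.

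Throughout, ``mirror'' has the Hodge-theoretic meaning of Definition \ref{defmirror}. We make no claim about homological mirror symmetry, or about conifolds which are not of the toric type above.

\section{Prerequisites}

A \emph{Calabi-Yau threefold} is a connected smooth complex projective threefold with trivial canonical bundle and $H^1(\mathcal O)=0$. Homology and cohomology have rational coefficients unless stated otherwise, and curve classes are regarded as elements of $H^4$.

\subsection{Mirror manifolds}
Let $\cN_\beta=\cN_\beta(V)$, $\beta\neq0$, be the genus zero Gromov-Witten invariants of a Calabi-Yau threefold $V$. For $t\in H^2(V;\bC)$, let $\Pi_V(t)\in H^{\ev}(V;\bC)$ be the class with components
\[
(2\pi i)^3,\quad (2\pi i)^2t,\quad 2\pi i\Big(\frac{t^2}2+\sum_\beta\cN_\beta e^{t\cdot\beta}\beta\Big),\quad
\frac{t^3}6+\zeta(3)\chi(V)+\sum_\beta\cN_\beta e^{t\cdot\beta}(t\cdot\beta-2)
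\]
in degrees $0,2,4,6$. This is Givental's $J$-function, normalized according to the Gamma class \cite{Ir}. The ring $H^{\ev}(V)$ is generated by $H^2(V)$, by the hard Lefschetz theorem. Hence a class $x\in H^{\ev}(V)$ is determined by the function $\int_V\Pi_V(t)\,x$, and even by its polynomial part.

\begin{df}\label{defmirror}
A family of Calabi-Yau threefolds $W$ over a simply connected complex manifold $S$ is a \emph{mirror} of $V$ if the following hold.
\begin{enumerate}
\item[(i)] $h^{1,1}(W)=h^{2,1}(V)$ and $h^{2,1}(W)=h^{1,1}(V)$.
\item[(ii)] There are a submersion $t$ from $S$ to the domain of convergence of $\Pi_V$, a relative holomorphic volume form, and a flat isomorphism $H_3(W;\bQ)\cong H^{\ev}(V;\bQ)$, such that the cycle corresponding to $x$ has period $\int_V\Pi_V(t)\,x$.
\end{enumerate}
\end{df}

In particular, the Yukawa coupling of $W$ in the coordinates $t$ is the quantum product of $V$.

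\subsection{Conifold transitions}
Let $\hX$ be a Calabi-Yau threefold and let $\hX\to\oX$ contract $k$ disjoint $(-1,-1)$-curves $C_1,\dots,C_k$ to the nodes of a projective variety. Let $\rho$ be the dimension of the span of the $[C_i]$, and let $D$ be the pullback of an ample class on $\oX$.

\begin{thm}\label{conifold}
{\rm(a) (\cite{Fr,Ti}, see also \cite{LLW})} $\oX$ is smoothable if and only if each $[C_i]$ lies in the span of the others. A smoothing $X$ is a Calabi-Yau threefold with
\[
h^{1,1}(X)=h^{1,1}(\hX)-\rho,\qquad h^{2,1}(X)=h^{2,1}(\hX)+k-\rho .
\]
Compatibly with products, $H^2(X)$ is the annihilator of the $[C_i]$ in $H^2(\hX)$, and $H^4(X)$ is the quotient of $H^4(\hX)$ by their span.

{\rm(b) (\cite{LR}, see also \cite{LLW})} One has $\sum_{D\cdot\beta=0}\cN_\beta(\hX)e^{t\cdot\beta}=\sum_i\Li_3(e^{t\cdot C_i})$. The invariants with $D\cdot\beta>0$ are unchanged by the flop of all the $C_i$. For $0\ne\beta'\in H^4(X)$, one has $\cN_{\beta'}(X)=\sum_{\beta\mapsto\beta'}\cN_\beta(\hX)$.
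\end{thm}

\begin{lem}\label{Aside}
Assume that $\Pi_{\hX}$ converges near the large radius limit. Let $t=D\log\lambda+t'$, with $t'$ in a bounded set and $|\lambda|$ small. Then $\Pi_{\hX}(t)$ converges if $\operatorname{Re}(t\cdot C_i)<0$ for all $i$. Suppose that the degree two part of $x\in H^{\ev}(\hX)$ annihilates all $C_i$. Then $\int\Pi_{\hX}(t)\,x$ extends holomorphically to the region $|t\cdot C_i|<2\pi$. If $X$ exists and $\bar x\in H^{\ev}(X)$ is the image of $x$, then
\[
\int_{\hX}\Pi_{\hX}(t)\,x=\int_X\Pi_X(t)\,\bar x\qquad\text{for }t\in H^2(X;\bC).
\]
\end{lem}

\begin{proof}
Let $\alpha$ be ample on $\hX$. For $n\gg0$ the class $nD-\alpha$ is ample on the flop. So $\alpha\cdot\beta\le nD\cdot\beta$ whenever $D\cdot\beta>0$ and $\cN_\beta\neq0$. Since $|\cN_\beta|$ grows at most exponentially in $\alpha\cdot\beta$, the sum over these $\beta$ converges absolutely for small $\lambda$. The remaining terms are polylogarithms. Their contribution to $\int\Pi_{\hX}(t)\,x$ is $x_0\sum_ig(t\cdot C_i)$, where $x_0$ is the degree zero part of $x$ and
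\[
g(y)=y\Li_2(e^y)-2\Li_3(e^y).
\]
As $g''(y)=ye^y/(1-e^y)$, the function $g$ is holomorphic for $|y|<2\pi$. The last claim follows from Theorem \ref{conifold}, because $g(0)=-2\zeta(3)$ and $\chi(X)=\chi(\hX)-2k$.
\end{proof}

\subsection{Hyperconifolds and their vanishing cycles}
A \emph{hyperconifold point of order} $m\ge1$ is the singular point, for $\eps=0$, of
\begin{equation}\label{hyper}
\{y_1y_2-y_3y_4=\eps\}/(\bZ/m),
\end{equation}
where $\bZ/m$ acts with weights $(1,-1,a,-a)$ and $a$ is prime to $m$. For $m=1$ it is a node. It is the toric singularity defined by a lattice parallelogram with primitive edges and $m-1$ interior lattice points. For $\eps\ne0$, the variety \eqref{hyper} is diffeomorphic to $L\times\bR^3$, where the lens space $L=S^3/(\bZ/m)$ is the \emph{vanishing cycle}.

The next lemma combines the standard criterion for nodes (cf.\ \cite{STY}) with the local resolutions of \cite{Da2}.

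\begin{lem}\label{resolve}
Let a Calabi-Yau threefold $Y$ degenerate, locally as in \eqref{hyper}, to a projective threefold $\oY$ with trivial dualizing sheaf whose singularities are hyperconifold points $p$ of orders $m_p$. Let $U$ be the smooth locus of $\oY$, let $k=\sum m_p$, and let $\rho$ be the dimension of the span of the vanishing cycles $[L_p]\in H_3(Y)$.

Then $\oY$ has a projective crepant resolution if and only if each $[L_p]$ with $m_p=1$ lies in the span of the other vanishing cycles. In that case there is such a resolution $\hY$ which is a Calabi-Yau threefold with
\[
h^{1,1}(\hY)=h^{1,1}(Y)+k-\rho,\qquad h^{2,1}(\hY)=h^{2,1}(Y)-\rho ,
\]
and for which $H_3(U)\to H_3(\hY)$ is onto. In any case, the image of $H_3(U)$ in $H_3(Y)$ consists of the classes orthogonal to all $[L_p]$.
\end{lem}

\begin{proof}
The space $U$ is homotopy equivalent to $Y\setminus\bigcup L_p$. The Thom isomorphism gives the last assertion, as well as $H^1(U)=0$ and the exact sequence
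\begin{equation}\label{thom}
0\to H^2(Y)\to H^2(U)\to\bigoplus_p\bQ\xrightarrow{\ ([L_p])\ }H^3(Y).
\end{equation}
The $p$-th component of the middle map is restriction to the link $L_p\times S^2$. A projective crepant resolution is small over each node, and an ample class restricts nontrivially to the link there. So the condition is necessary.

If it holds, \eqref{thom} gives a class $e\in H^2(U)$ which is nonzero on the link of every node. Choose at each node the small resolution on whose exceptional curve $e$ is positive. If $m_p\ge2$, perform star subdivisions of the parallelogram at all its interior lattice points. This gives a crepant resolution of $p$ with a relatively ample divisor supported on the exceptional set. Let $E$ be the sum of these divisors, $\hY$ the resulting compact complex manifold, and $Z$ the full exceptional set. Each component of $Z$ is a deformation retract of a smooth toric variety which is projective over an affine one. Hence $Z$ has no odd homology. It follows that $H_3(U)\to H_3(\hY)$ is onto and that
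\begin{equation}\label{exc}
0\to H_4(Z)\to H^2(\hY)\to H^2(U)\to0
\end{equation}
is exact.

Since $H^1(U)=0$, any projective resolution of $\oY$ has $b_1=0$. The singularities are rational, so $H^1(\oY,\mathcal O)=0$. Serre duality then gives $H^2(\hY,\mathcal O)=H^2(\oY,\mathcal O)=0$. Thus, lifting $e$ to $\hY$, a multiple of $e+nE$ is the class of a line bundle. For $n\gg0$ this bundle is ample over $\oY$, so $\hY$ is projective. Finally, \eqref{thom} and \eqref{exc} give $b_2(\hY)=b_2(Y)+k-\rho$, and $\chi(\hY)=\chi(Y)+2k$ because the parallelogram of $p$ is cut into $2m_p$ triangles.
\end{proof}

The construction uses only the class $e$ and the local coordinates. It therefore applies simultaneously to an equisingular family over a simply connected base.

\subsection{Toric complete intersections}\label{toric}
We follow \cite{BB}. Let $M$ and $N$ be dual lattices of rank $d=r+3$. Let $\Delta_1,\dots,\Delta_r\subset M_\bR$ and $\nabla_1,\dots,\nabla_r\subset N_\bR$ be dual nef partitions. These are lattice polytopes containing $0$, with
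\[
\la u,v\ra\ge-\delta_{ij}\qquad(u\in\Delta_i,\ v\in\nabla_j),
\]
and $\sum\Delta_i$ and $\sum\nabla_j$ are reflexive, with polars $\conv(\bigcup\nabla_j)$ and $\conv(\bigcup\Delta_i)$. Let $A_j$ and $B_i$ be the sets of nonzero lattice points of $\nabla_j$ and $\Delta_i$. The disjoint unions $A=\bigsqcup A_j$ and $B=\bigsqcup B_i$ are the sets of nonzero lattice points of the two polars. The convex function $\varphi_i=-\min_{u\in\Delta_i}\la u,\cdot\ra$ is integral and linear on each cone of the face fan of $\conv A$, and equals $\delta_{ij}$ on $A_j$. The functions $\psi_j$ on $M_\bR$ are defined symmetrically.

Let $\Sigma$ be a projective fan refining the face fan of $\conv A$, with rays generated by elements of $A$. Let $\oX\subset\bP_\Sigma$ be the complete intersection of general sections with Newton polytopes $\Delta_1,\dots,\Delta_r$. Choose a projective simplicial refinement $\hS$ of $\Sigma$ using all of $A$. Let $\hX\subset\bP_{\hS}$ be the preimage of $\oX$, and let $D_v\in H^2(\hX)$, $v\in A$, be the restrictions of the toric divisors.

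\begin{ass}\label{ass}
The threefold $\oX$ is connected and has only nodes, and the classes $D_v$ span $H^2(\hX)$.
\end{ass}

We assume this from now on. Since $\oX$ is transverse to the orbits $O_\theta$, a cone $\theta\in\Sigma$ whose orbit meets $\oX$ is either smooth or the cone over a unit parallelogram, with generators satisfying
\[
v_1+v_3=v_2+v_4 .
\]
Let $\Theta$ be the set of cones of the second kind whose orbit meets $\oX$. Put $k_\theta=\#(\oX\cap O_\theta)$, so that $k=\sum_\Theta k_\theta$. The Calabi-Yau threefold $\hX$ is a small resolution of $\oX$. The $k_\theta$ exceptional curves over $O_\theta$ have a common class $\beta_\theta$. We number the generators so that $\ell_\theta:=(D_v\cdot\beta_\theta)_{v\in A}$ has entries $1,-1,1,-1$ at $v_1,\dots,v_4$. Its other entries vanish.

Fix a projective simplicial fan $T$ refining the face fan of $\conv B$ and using all of $B$. For $b\in(\bC^*)^A$, the Batyrev-Borisov mirror $Y_b\subset\bP_T$ and its volume form are given by
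\[
\sum_{v\in A_j}b_v\chi^v=1\quad(1\le j\le r),\qquad
\Omega_b=\Res\frac{d\log\chi_1\wedge\dots\wedge d\log\chi_d}{\prod_j\big(1-\sum_{v\in A_j}b_v\chi^v\big)} ,
\]
the equations being read as sections of the line bundles with polytopes $\nabla_j$.

Put $[x]_n=\Gamma(1+x+n)/\Gamma(1+x)$, $H_j=\sum_{A_j}D_v$ and $|\ell|_j=\sum_{A_j}\ell_v$. Define
\begin{equation}\label{I}
I(b)=e^{\sum D_v\log b_v}\sum_\ell b^\ell\,\frac{\prod_j[H_j]_{|\ell|_j}}{\prod_v[D_v]_{\ell_v}}
=\varpi(b)\big(1+t(b)+\cdots\big),
\end{equation}
where $\varpi$ is a scalar, $t(b)\in H^2(\hX;\bC)$, and the dots stand for classes of higher degree. The sum is over those $\ell\in\bZ^A$ with $\sum\ell_vv=0$ for which $\{v:\ell_v<0\}$ spans a cone of $\hS$. Such $\ell$ satisfy $\varphi\cdot\ell:=\sum\varphi(v)\ell_v\ge0$ for every convex $\varphi$ which is linear on the cones of $\hS$. The term indexed by $\ell$ is divisible by $\prod_{\ell_v<0}D_v$.

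Fix a strictly convex integral function $\alpha$ on $\hS$. The \emph{limit region} is the set of $b$ with $|b^\ell|<\epsilon^{\alpha\cdot\ell}$ for all $\ell\ne0$ in \eqref{I}, where $\epsilon>0$ is small.

\begin{thm}\label{known}
{\rm(a) (\cite{Bat1}, \cite[Thm.~4.15]{BB})} A general $Y_b$ is a Calabi-Yau threefold with $h^{1,1}(Y_b)=h^{2,1}(\hX)$ and $h^{2,1}(Y_b)=h^{1,1}(\hX)$.

{\rm(b) (\cite{Gi,CCIT}, \cite[\S4]{Ir})} The series $I$ converges in the limit region, $\Pi_{\hX}$ converges near the large radius limit, and
\[
\varpi\,\Pi_{\hX}(t(b))=(2\pi i)^{3-\deg/2}\big(I(b)+\zeta(3)\,\varpi\,c_3(\hX)\big).
\]

{\rm(c) (\cite[Thm.~5.7]{Ir})} For general positive real $b$ in the limit region, the period of $\Omega_b$ over the cycle $Y_b\cap\bR_{>0}^d$ is a fixed nonzero rational multiple of $\varpi\int_{\hX}\Pi_{\hX}(t(b))\big(1+c_2(\hX)/24\big)$.
\end{thm}

In \cite{Ir} the set $A$ is assumed to generate $N$. This is no restriction here. Passing to the sublattice generated by $A$ replaces $\hX$ by a deformation of an \'etale cover. The $I$- and $J$-functions pull back to the cover, and both sides of (c) change by rational factors.

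\begin{cor}\label{periods}
There is a flat isomorphism $H_3(Y_b)\cong H^{\ev}(\hX)$ for which the cycle $x$ has period
\begin{equation}\label{period}
\int_x\Omega_b=\varpi(b)\int_{\hX}\Pi_{\hX}(t(b))\,x .
\end{equation}
The intersection form is a nonzero multiple of $\int x^*y$, where $x^*=(-1)^{\deg/2}x$.
\end{cor}

\begin{proof}
Moving $b_v$ once around $0$ multiplies $\Pi_{\hX}(t(b))$ by $e^{D_v}$. By (c), the right side of \eqref{period} is therefore the period of a rational cycle when $x=(1+c_2/24)\,e^{\sum n_vD_v}$ with $n_v\in\bZ$. These classes span $H^{\ev}(\hX)$, whose dimension is $b_3(Y_b)$ by (a). This gives the isomorphism.

Let $Q$ be the cup product form on $H^3(Y_b)\cong H^{\ev}(\hX)$. It is invariant under all $e^{D_v}$, so $Q(x,y)=f(x^*y)$ with $f=Q(1,\cdot)$. Since $Q$ is skew, $f$ vanishes on $H^0\oplus H^4$. The leading term of the identity $Q(\Omega,b_v\partial\Omega/\partial b_v)=0$ gives $f(D_v)=0$. So $f$ is a multiple of $\int_{\hX}$, and the same then holds for the dual form on homology.
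\end{proof}

\section{Main results}

\subsection{Construction}\label{construction}
We write $b=sa$, with $s\in\bC^*$ and $a\in(\bC^*)^A$, and study $Y_b$ for small $s$.

Identify a cone $\tau\in T$ with its set of generators, and put $\tau_j=\tau\cap B_j$. Split $M=M_\tau\oplus M'$, where $M_\tau=M\cap\bR\tau$. The affine chart of $\tau$ is then $(\bC^\tau/G_\tau)\times O_\tau$, with $G_\tau=M_\tau/\bZ\tau$. In coordinates $(z,x)$ on $\bC^\tau\times O_\tau$ we have $\chi^v=x^v\prod_uz_u^{\la u,v\ra}$, and $Y_b$ is given by
\begin{equation}\label{chart}
w_j=s\,h_j(z,x),\qquad\text{where}\quad w_j=\prod_{u\in\tau_j}z_u,\quad h_j=w_j\sum_{v\in A_j}a_v\chi^v .
\end{equation}
The functions $w_j$ and $h_j$ are regular and $G_\tau$-invariant. Indeed, represent $g\in G_\tau$ by $\sum g_uu$ with $0\le g_u<1$. Then $\sum_{\tau_j}g_u=\psi_j(g)$ is an integer. Moreover $\sum_\tau g_u\neq1$, since $T$ uses all of $B$. Applying this to $g$ and to $-g$, we obtain:
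\begin{equation}\label{four}
\parbox{0.82\textwidth}{a nontrivial element of $G_\tau$ moves at least four coordinates, and it never moves exactly one of the coordinates indexed by a given $\tau_j$.}
\end{equation}

As $s\to0$, the variety $Y_b$ tends to the union of the orbits $O_\tau$ for which all $\tau_j$ are nonempty. Call such $\tau$ \emph{central}, and put $J=J(\tau)=\{j:|\tau_j|\ge2\}$. Then
\begin{equation}\label{dim}
\dim O_\tau=3-\sum_{j\in J}(|\tau_j|-1)\le3-|J| .
\end{equation}
The restriction of $h_j$ to $O_\tau$ is $\sum a_vx^v$, summed over the lattice points of the face
\[
F_j=\{v\in\nabla_j:\ \la u,v\ra=-\delta_{ij}\text{ for all $i$ and all }u\in\tau_i\}.
\]
This face is nonempty because $\psi_j$ is linear on $\tau$. Let $\sigma(\tau)$ be the cone spanned by the $F_j$ with $j\in J$. The singular points of the mirror conifold will be indexed by
\[
\cP=\{p=(\tau,\theta):\ \tau\text{ central},\ \theta\in\Theta,\ \theta\subset\sigma(\tau)\},
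\]
and will have orders $m_p=|G_\tau|$.

\begin{lem}\label{comb}
{\rm(a)} $\sigma(\tau)$ is a union of cones of $\Sigma$, each of which is smooth or belongs to $\Theta$.

{\rm(b)} Let $(\tau,\theta)\in\cP$. Then $|\tau_j|=2$ for $j\in J$, and after possibly exchanging $v_2$ and $v_4$, one of the following holds.
\begin{enumerate}
\item[(I)] $J=\{j\}$, all of $v_1,\dots,v_4$ lie in $F_j$, the vectors $v_2-v_1$ and $v_4-v_1$ form a basis of $\tau^\perp\cap N$, and $G_\tau$ is trivial.
\item[(II)] $J=\{i,j\}$, $v_1,v_2\in F_i$, $v_3,v_4\in F_j$, and $v_2-v_1$ generates $\tau^\perp\cap N$. The group $G_\tau$ is cyclic. It acts as in \eqref{hyper} on the coordinates indexed by $\tau_i\cup\tau_j$, and trivially on the others.
\end{enumerate}

{\rm(c)} For each $\theta\in\Theta$, one has $k_\theta=\sum_{\tau:\,(\tau,\theta)\in\cP}|G_\tau|$.
\end{lem}

\begin{proof}
(a) Let $\bar u_i$ be the barycenter of $\tau_i$. The point $\sum_{i\in J}\bar u_i+\frac12\sum_{i\notin J}\bar u_i$ lies in $\sum\Delta_i$. It takes the value $-1$ at $v\in\nabla_j$ exactly when $j\in J$ and $v\in F_j$. So $\sigma(\tau)$ is a cone of the face fan, and hence a union of cones $\theta\in\Sigma$. The equations of $\oX\cap O_\theta$ are general with Newton polytopes
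\[
\Delta_i^\theta=\{u\in\Delta_i:\ \la u,\cdot\ra=-\varphi_i\text{ on }\theta\}.
\]
For $\theta\subset\sigma(\tau)$, the polytope $\Delta^\theta_i$ contains $\tau_i$, and it contains $0$ if $i\notin J$. So the $r$ polytopes contain linearly independent segments, and $\oX$ meets $O_\theta$ by Bernstein's theorem. Now use Assumption \ref{ass}.

(b) Each $F_j$ lies in a translate of $\tau^\perp$. By \eqref{dim}, $\dim\sigma(\tau)\le|J|+\dim O_\tau\le3$. Since $\dim\theta=3$, both inequalities are equalities. So $|\tau_j|=2$ for $j\in J$, and $\tau^\perp$ is the common kernel in $\bR\theta$ of the nonzero linear functions $\varphi_j|_\theta$, $j\in J$. Each generator of $\theta$ lies in exactly one $F_j$ with $j\in J$, and every such $j$ occurs. Applying the $\varphi_j$ to $v_1+v_3=v_2+v_4$ leaves only (I) and (II). The claims on $\tau^\perp\cap N$ hold because $v_1,v_2,v_4$ is a basis of $N\cap\bR\theta$. Those on $G_\tau$ follow from \eqref{four}.

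(c) By Bernstein's theorem, $k_\theta$ is the mixed volume of the $\Delta_i^\theta$ with respect to the rank $r$ lattice $\theta^\perp\cap M$. The cone over the Cayley polytope $\conv\bigcup_i(\Delta_i\times\{e_i\})\subset M_\bR\times\bR^r$ is $\{(m,n):n_j\ge\psi_j(m)\text{ for all }j\}$. Hence $T$ triangulates this polytope. A maximal simplex has as vertices all the $(0,e_i)$, together with the $(u,e_i)$, $u\in\tau_i$, for a maximal cone $\tau$.

Restrict this triangulation to the face spanned by the $\Delta_i^\theta\times\{e_i\}$. The mixed volume is the sum of the volumes of the mixed cells \cite{HS}. These correspond to the simplices in the face which have exactly two vertices over each $e_i$. The volume of a cell is the index in $\theta^\perp\cap M$ of the lattice spanned by its $r$ edges. Such a simplex is maximal in the face, so it contains $(0,e_i)$ if and only if $0\in\Delta_i^\theta$, that is, if and only if $\theta\cap A_i=\emptyset$. The mixed cells thus correspond to the cones $\tau$ with $\tau_i\subset\Delta_i^\theta$ for all $i$, and with $|\tau_i|=2$ or $1$ according as $\theta$ meets $A_i$ or not. By (b), these are exactly the $\tau$ with $(\tau,\theta)\in\cP$.

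For such $\tau$, the linear map $(\psi_j)_{j\in J}:M_\tau\to\bZ^J$ is already surjective on $\bZ\tau$. Its kernel on $M_\tau$ is $\theta^\perp\cap M$, and its kernel on $\bZ\tau$ is spanned by the edges of the cell. So the volume of the cell is $|G_\tau|$.
\end{proof}

The following proposition accounts for all singularities of the mirror family near the locus of interest.

\begin{prop}\label{local}
There is an arbitrarily small closed polydisc $C\subset(\bC^*)^A$ centered at $\mathbf 1=(1,\dots,1)$ with the following property. Let $K\subset(\bC^*)^A$ be a compact set on which $c^{\ell_\theta}\ne1$ for all $\theta\in\Theta$. Then there are a strictly convex integral function $\omega$ on $\Sigma$, positive on $A$, and $\delta>0$, such that for
\[
b_v=\lambda^{\omega(v)}c_v,\qquad \bD=\{|\lambda|<\delta\}\times C,\qquad\bD^*=\bD\setminus\{\lambda=0\},
\]
the following hold.
\begin{enumerate}
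\item[(a)] The family $Y_b$ is smooth for $c\in K$ and $0<|\lambda|<\delta$.
\item[(b)] Over $\bD^*$ there are disjoint regions $R_p\subset\bP_T$, $p\in\cP$, whose complements in the $Y_b$ form a smooth fiber bundle of compact manifolds with boundary. The set $Y_b\cap R_p$ is a Milnor ball in \eqref{hyper}, with $m=m_p$ and with $\eps=\eps_p(\lambda,c)$ holomorphic on $\bD$.
\item[(c)] The period $\pi_p=\int_{L_p}\Omega_b$ is the product of $\eps_p$ and a holomorphic unit on $\bD$. For $p=(\tau,\theta)$,
\[
\pi_p(0,c)=\pm(2\pi i)^2\log c^{\ell_\theta}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose a strictly convex integral function $\varphi$ on $\Sigma$, positive on $A$. After replacing it by a multiple, there is for each $\theta\in\Theta$ an $m_\theta\in M$ such that $\varphi-m_\theta$ vanishes on $\theta$ and is positive on $A\setminus\theta$. We first use three independent parameters $\eta,\lambda,c$, and put
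\[
s=\eta^2,\qquad a_v=\lambda^{\varphi(v)}c_v .
\]

\emph{Step 1: the local models.} Let $p=(\tau,\theta)\in\cP$. A translation by an element of the torus replaces $\varphi$ by $\varphi-m_\theta$. In the translated chart substitute $z_u=\eta Z_u$. The equations \eqref{chart} become
\begin{equation}\label{scaled}
\prod_{u\in\tau_j}Z_u=h_j(\eta Z,x)\quad(j\in J),\qquad
Z_u=\eta\,h_j(\eta Z,x)\quad(\tau_j=\{u\}).
\end{equation}
They are holomorphic in $(\eta,\lambda,c)$ near $(0,0,\mathbf 1)$. The powers of $\eta$ cancel in $\Omega_b$, which pulls back to $\pm|G_\tau|$ times the residue of $dZ\wedge d\log x$ along \eqref{scaled}.

By Lemma \ref{comb}(b), the function $\xi=b_{v_2}\chi^{v_2}/b_{v_1}\chi^{v_1}$, together with $\xi'=b_{v_4}\chi^{v_4}/b_{v_1}\chi^{v_1}$ in case (I), gives coordinates on $O_\tau$. Put $q=c^{\ell_\theta}$. At $\eta=\lambda=0$ only the monomials of $\theta$ survive. The second group of equations then reads $Z_u=0$. After absorbing monomial units in the $Z_u$, the first group reads
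\begin{align*}
\text{(I)}\quad&Z_1Z_2=1+\xi+\xi'+q\xi\xi',\\
\text{(II)}\quad&Z_1Z_2=1+\xi,\qquad Z_3Z_4=1+q\xi .
\end{align*}
For $q=1$ there is a node at $Z=0$, $\xi=\xi'=-1$. Fix a small Milnor ball around this point in the coordinates $(Z,\xi,\xi')$, omitting $\xi'$ in case (II). Let $R_p$ be its image in $\bP_T$, which depends on the parameters. By the implicit function theorem and the equivariant Morse lemma with parameters, $Y_b\cap R_p$ has the form \eqref{hyper}, with $\eps$ holomorphic in $(\eta,\lambda,c)$. This holds for small $\eta,\lambda$ and for $c$ in a small polydisc $C$. As for any threefold node, the period of a volume form over the vanishing sphere is $\eps$ times a holomorphic unit.

We compute $\pi_p$ at $\eta=\lambda=0$. The factor $|G_\tau|$ in $\Omega_b$ cancels the degree of $S^3\to L_p$. In case (II), the residue is $d\log Z_1\wedge d\log Z_3\wedge d\log\xi$, and $S^3$ is fibered in two-tori over the segment from $\xi=-1$ to $\xi=-1/q$. In case (I), the residue is $d\log Z_1\wedge d\log\xi\wedge d\log\xi'$. Here $S^3$ is fibered in circles over a disc, whose boundary is the loop on the curve $\xi'=-(1+\xi)/(1+q\xi)$ enclosing $\xi=-1$ and $\xi=-1/q$. By Stokes' theorem the period is $\pm2\pi i\oint\log(-\xi)\,d\log\xi'$. In both cases we get $\pm(2\pi i)^2\log q$.

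\emph{Step 2: the limit $s\to0$.} Call a point of $Y_b$ \emph{bad} if, in a chart, it has a nontrivial stabilizer or the differentials of the equations \eqref{chart} are dependent at it. For central $\tau$, call $y\in O_\tau$ \emph{degenerate} for $a$ if there is a multiplier $\mu\in\bC^J\setminus\{0\}$ with
\begin{equation}\label{degenerate}
\mu_jh_j(y)=0\quad(j\in J),\qquad\sum_{j\in J}\mu_j\,d_xh_j(y)=0 .
\end{equation}
Let $s\to0$ along a sequence, let $a$ converge in $(\bC^*)^A$, and let bad points converge to $y\in O_\tau$. Then $\tau$ is central. We claim that $y$ is degenerate.

Suppose first that the differentials are dependent, with coefficients $\mu\in\bC^r$ of norm one, which we may assume to converge. Then $\sum_i\mu_id_xh_i=0$ and
\begin{equation}\label{lagrange}
\mu_j\frac{\partial w_j}{\partial z_u}=s\sum_i\mu_i\frac{\partial h_i}{\partial z_u}\qquad(u\in\tau_j).
\end{equation}
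For $j\notin J$ this gives $\mu_j\to0$. Multiplying \eqref{lagrange} by $z_u$ and using $w_j=sh_j$ gives $\mu_jh_j=O(z_u)\to0$. So \eqref{degenerate} holds in the limit.

Suppose instead that the points are fixed by some $g\neq0$ in $G_\tau$. If $g$ moves a coordinate indexed by $\tau_j$, then $w_j=0$ at these points, and so $h_j(y)=0$. This rules out $\dim O_\tau=0$, where $h_j(y)$ is a single nonzero monomial. By \eqref{four} and \eqref{dim}, the only possibility left is that $J=\{i,j\}$, $|\tau_i|=|\tau_j|=2$, and $g$ moves all four coordinates. Then $h_i(y)=h_j(y)=0$ on the curve $O_\tau$, so $y$ is degenerate.

We also record an estimate. If $|\tau_j|=2$ and the multiplier has $\mu_j\neq0$ for all $j\in J$, then
\begin{equation}\label{Os}
z_u=O(s)\qquad\text{for all }u\in\tau
\end{equation}
at the bad points. For $j\notin J$ this follows from \eqref{chart}. For $j\in J$ it follows from \eqref{lagrange} in the first case, and $z_u=0$ in the second.

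\emph{Step 3: the limit $\lambda\to0$.} Let $\lambda\to0$ along a sequence, let $c$ converge in $(\bC^*)^A$, and take degenerate points $x\in O_\tau$ with multipliers $\mu$. We may assume that the set of $j$ with $\mu_j\ne0$ is constant. The corresponding $F_j$ span a face $\sigma'$ of $\sigma(\tau)$. For a lattice point $v$ of such an $F_j$, put $\nu_v=\mu_ja_vx^v$. All points of $F_j$ have the same restriction to $M_\tau$, so \eqref{degenerate} implies
\[
\sum_v\nu_v\,v=0 .
\]
Rescale $\mu$ so that $\max|\nu_v|=1$, and pass to a limit $\nu^\infty$.

We have $\log|\nu_v|=(\varphi(v)-l(v))\log|\lambda|+O(1)$, where $l$ is a linear function on $\sigma'$ varying along the sequence. Thus $l(v)\le\varphi(v)+o(1)$ for all $v\in A\cap\sigma'$, and $l(v)\to\varphi(v)$ on the support of $\nu^\infty$. Let $v^*$ be the sum of the points of that support. Expressing $v^*$ through the generators of a cone of $\Sigma$ in $\sigma'$, we find
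\[
\sum_{\nu^\infty_v\neq0}\varphi(v)=\lim l(v^*)\le\varphi(v^*).
\]
By strict convexity, the support lies in a single cone $\theta\subset\sigma'$ of $\Sigma$. It carries a linear relation, so $\theta\in\Theta$ by Lemma \ref{comb}(a), and $\nu^\infty$ is a nonzero multiple of $\ell_\theta$. It follows that $(\tau,\theta)\in\cP$, that $\mu_j\ne0$ for all $j\in J$, and that
\[
\xi=\frac{\nu_{v_2}}{\nu_{v_1}}\to-1,\qquad
c^{\ell_\theta}=\frac{\nu_{v_1}\nu_{v_3}}{\nu_{v_2}\nu_{v_4}}\to1 .
\]
In case (I) also $\xi'\to-1$.

\emph{Step 4: conclusion.} Enlarge $K$ to a compact semialgebraic set on which $|c^{\ell_\theta}-1|\ge\delta_0>0$ for all $\theta\in\Theta$. Consider the statement
\begin{itemize}
\item[$(*)$] the $R_p$ are disjoint, and every bad point of $Y_b$ lies in the interior of some $R_{(\tau,\theta)}$ with $|c^{\ell_\theta}-1|<\delta_0$.
\end{itemize}
We claim that for each small value of $|\lambda|>0$, it holds for all $c\in K\cup C$ and all sufficiently small $\eta\ne0$.

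By Step 3, every degenerate point has $\xi,\xi'$ close to $-1$ and $c^{\ell_\theta}$ close to $1$, for some $(\tau,\theta)\in\cP$, and all its multipliers have nonzero entries. By Step 2, bad points can only tend to degenerate points as $\eta\to0$, and then $Z=O(\eta)$ by \eqref{Os}. This proves the second half of $(*)$. As $\eta\to0$, the region $R_{(\tau,\theta)}$ shrinks to a compact subset of $O_\tau$. On that subset the monomials of $\theta$ in each $h_j$, $j\in J$, have comparable size and dominate all the others. These subsets are therefore disjoint, which proves the first half.

The statement $(*)$ is semialgebraic in $(\eta,\lambda,c)$. So the admissible bound for $|\eta|$ can be taken to be a positive semialgebraic function of $|\lambda|$. Such a function exceeds $|\lambda|^n$ near $0$ for some $n\ge1$. Put $\eta=\lambda^n$, that is, $\omega=\varphi+2n\sum_j\varphi_j$. Then (a) follows from $(*)$, while (b) and (c) follow from $(*)$, Step 1 and Ehresmann's theorem.
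\end{proof}

We apply the proposition as follows. Consider the path $c_v=\varrho^{\alpha(v)}$, for $\varrho_0\le\varrho\le\varrho_1<1$, starting in the limit region and ending in the interior of $C$. Along it $0<c^{\ell_\theta}<1$. Let $K$ be a small compact neighborhood of the path. Since $\omega\cdot\ell\ge0$ in \eqref{I}, the point $b$ lies in the limit region at the start of the path. We continue $\varpi$, $t$ and the isomorphism of Corollary \ref{periods} along the path to $\bD^*$, using real logarithms of the $c_v$. The class $D=\sum\omega(v)D_v$ is the pullback of an ample class on $\oX$.

\subsection{Main theorem}
Recall that $k$ is the number of nodes of $\oX$, and that $\rho$ is the dimension of the span of the classes $\beta_\theta$.

\begin{thm}\label{main}
Let $\oX$ be a Batyrev-Borisov complete intersection satisfying Assumption \ref{ass}.

\noindent{\rm(a)} The equations $t\cdot\beta_\theta=0$, $\theta\in\Theta$, define a nonempty submanifold $S\subset\bD^*$ of codimension $\rho$. For $b\in S$, the singularities of $\oY=Y_b$ are hyperconifold points $p\in\cP$, of orders $m_p$ with $\sum m_p=k$. If $\oX$ is a hypersurface, they are $k$ nodes. Under $H_3(Y)\cong H^{\ev}(\hX)$, the vanishing cycle of $p=(\tau,\theta)$ in a nearby smooth fiber $Y$ is $\pm\beta_\theta$.

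\noindent{\rm(b)} $\oY$ has a projective crepant resolution $\hY$ if and only if $\oX$ has a smoothing $X$.

\medskip
Moreover, when these conditions hold:

\noindent{\rm(c)} $h^{1,1}(\hY)=h^{2,1}(X)$ and $h^{2,1}(\hY)=h^{1,1}(X)$.

\noindent{\rm(d)} Over the universal cover of $S$, the threefolds $\hY$ form a mirror of $X$, with mirror map $t|_S$ and volume form $\Omega_b/\varpi$.
\end{thm}

\begin{rem}\label{hyp}
(i) Here $S$ is understood in a small neighborhood of $(0,\mathbf 1)$. The individual orders $m_p$ may depend on the fan $T$.

(ii) Let $\Sigma$ be the face fan and $\oX$ be nodal. The rest of Assumption \ref{ass} is then automatic in two cases. If $r=1$, the two-dimensional faces of $\conv A$ have no interior lattice points, so $H^2(\hX)$ is toric by \cite{Bat1}. If the $r$ hypersurfaces are ample, then $\operatorname{Cl}(\bP_\Sigma)\to\operatorname{Cl}(\oX)$ is an isomorphism by the Lefschetz theorem of \cite{RS}.
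\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
(a) For $c$ near the chosen path and $0<|\lambda|<\delta$, the family is smooth, and the monodromy around $\lambda=0$ is the unipotent operator $e^D$. So every period has the form $\sum_i(\log\lambda)^ig_i(\lambda,c)$ with $g_i$ single-valued and holomorphic. Near the start of the path, the $g_i$ are holomorphic at $\lambda=0$ by \eqref{I}. Their Laurent coefficients in $\lambda$ are holomorphic in $c$, so this remains true along the whole path. Call $\sum_i(\log\lambda)^ig_i(0,c)$ the \emph{leading part} of the period.

A cycle is determined by the leading part of its period. Indeed, near the start of the path the leading part is a series in the $c^\ell$ with $\omega\cdot\ell=0$, whose coefficients are polynomials in logarithms. The term $\ell=0$ is the polynomial part of $\int\Pi_{\hX}(t)\,x$, evaluated at $t=\sum D_v\log b_v$, and this determines $x$.

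Next we claim that
\begin{equation}\label{leading}
\varpi=1+O(\lambda),\qquad t=D\log\lambda+\sum_vD_v\log c_v+O(\lambda).
\end{equation}
Only those $\ell$ with at most one negative entry contribute to $\varpi$ and $\varpi t$. Let $\ell\neq0$ be one of them, with $\omega\cdot\ell=0$. Since $\omega>0$ on $A$, there is a negative entry $\ell_v$. By strict convexity, the points with positive entries lie in one cone of $\Sigma$, and $v$ is a positive combination of them. So $v\in A$ does not generate a ray of $\Sigma$. A cone containing such a point is neither smooth nor in $\Theta$, so its orbit misses $\oX$. Hence $D_v=0$ on $\hX$, and the term indexed by $\ell$ vanishes. This proves \eqref{leading}.

The cycle $\beta_\theta$ has period $(2\pi i)^2\varpi\,t\cdot\beta_\theta$, with leading part $(2\pi i)^2\log c^{\ell_\theta}$. By Proposition \ref{local}(c), the cycle $\pm L_p$ has the same leading part. Therefore
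\begin{equation}\label{key}
[L_p]=\pm\beta_\theta,\qquad\pi_p=\pm(2\pi i)^2\varpi\;t\cdot\beta_\theta\qquad(p=(\tau,\theta)).
\end{equation}
Every $\theta\in\Theta$ occurs here, by Lemma \ref{comb}(c).

Let $\Lambda^\perp\subset H_3(Y)$ be the space of cycles orthogonal to all $L_p$. By \eqref{key} and Corollary \ref{periods}, it consists of the $x$ whose degree two part annihilates all $\beta_\theta$. By the Thom isomorphism, such a cycle can be represented outside the regions $R_p$. By Proposition \ref{local}(b), its period is then holomorphic on the universal cover of $\bD^*$. This applies to $\varpi$ and to the components of $\varpi t$, which are periods of classes in $H^6$ and $H^4$. Together with \eqref{leading}, it shows that $\varpi$ and $t-D\log\lambda$ are holomorphic on $\bD$, after shrinking $\delta$.

Since the $D_v$ span $H^2(\hX)$, the map $t-D\log\lambda$ is a submersion in the variables $c$, and it vanishes at $(0,\mathbf 1)$. So $S$ is a nonempty submanifold of codimension $\rho$, and $t|_S$ is a submersion to the annihilator of the $\beta_\theta$. By \eqref{key} and Proposition \ref{local}(c), $S$ is the common zero locus of all the $\eps_p$. The description of the singularities now follows from Proposition \ref{local}(b), and $\sum m_p=k$ from Lemma \ref{comb}(c). If $r=1$, only case (I) occurs, so all $m_p=1$.

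(b) By Theorem \ref{conifold}(a), $\oX$ is smoothable if and only if
\begin{equation}\label{crit}
\text{each $\beta_\theta$ with $k_\theta=1$ lies in the span of the $\beta_{\theta'}$, $\theta'\ne\theta$.}
\end{equation}
We compare this with the criterion of Lemma \ref{resolve}, which applies because $\Omega_b$ trivializes the dualizing sheaf of $\oY$. Let $p=(\tau,\theta)$ have $m_p=1$. If $k_\theta\ge2$, Lemma \ref{comb}(c) provides another point $p'=(\tau',\theta)$. Then $[L_p]=\pm[L_{p'}]$, so $p$ imposes no condition. If $k_\theta=1$, there is exactly one point of $\cP$ over $\theta$, it is a node, and by \eqref{key} the condition it imposes is the one in \eqref{crit}.

(c) By \eqref{key}, the vanishing cycles span a space of dimension $\rho$. Lemma \ref{resolve} and Theorems \ref{known}(a) and \ref{conifold}(a) give
\begin{align*}
h^{1,1}(\hY)&=h^{2,1}(\hX)+k-\rho=h^{2,1}(X),\\
h^{2,1}(\hY)&=h^{1,1}(\hX)-\rho=h^{1,1}(X).
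\end{align*}

(d) By \eqref{leading} and Lemma \ref{Aside}, the right side of \eqref{period} converges along the whole path when $\lambda$ is small. So \eqref{period} holds there by analytic continuation. For $x\in\Lambda^\perp$ both sides extend holomorphically to the universal cover of $\bD^*$. Restricting to $S$ and using Lemma \ref{Aside} again, we obtain
\begin{equation}\label{final}
\int_x\Omega_b/\varpi=\int_X\Pi_X(t)\,\bar x\qquad(x\in\Lambda^\perp,\ b\in S).
\end{equation}
Here $\bar x$ runs through all of $H^{\ev}(X;\bQ)$.

The family $\oY$ is equisingular along $S$, so the resolutions $\hY$ form a smooth family over its universal cover. By Lemma \ref{resolve}, $H_3(U)$ maps onto both $\Lambda^\perp$ and $H_3(\hY)$. Hence the periods of $\Omega_b/\varpi$ over the rational cycles of $\hY$ are exactly the functions \eqref{final}. As $t|_S$ is a submersion to $H^2(X;\bC)$, such a function determines $\bar x$. We get a flat surjection $H_3(\hY;\bQ)\to H^{\ev}(X;\bQ)$ compatible with periods. By (c) the two spaces have the same dimension, so it is an isomorphism.
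\end{proof}

\subsection{On the equations of the mirror family}
In \cite{BCKS1,BCKS2,BK} the mirror conifolds are sought on the locus
\[
S_0=\{b:\ b_{v_1}b_{v_3}=b_{v_2}b_{v_4}\text{ for all }\theta\in\Theta\}.
\]
We now compare $S_0$ with $S$.

\begin{prop}\label{binomial}
Let $\theta\in\Theta$. Suppose that some $m\in M_\bR$ takes the value $-1$ on the generators of $\theta$ and is nonnegative on $A\setminus\theta$. Then, near $(0,\mathbf 1)$, the equations $t\cdot\beta_\theta=0$ and $b^{\ell_\theta}=1$ define the same hypersurface. If this holds for all $\theta$, then $S=S_0$ there.
\end{prop}

\begin{proof}
Both hypersurfaces are smooth, so it suffices to show that $t\cdot\beta_\theta$ vanishes where $b^{\ell_\theta}=c^{\ell_\theta}=1$. To compute $\varpi\,t\cdot\beta_\theta$, replace $D_v$ by $y(\ell_\theta)_v$ and $H_j$ by $0$ in \eqref{I}, and differentiate at $y=0$. Since $\Gamma(1+y)\Gamma(1-y)=1+O(y^2)$, this gives
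\begin{equation}\label{correction}
\varpi\,\big(t\cdot\beta_\theta-\log c^{\ell_\theta}\big)=\sum_\ell b^\ell\,\frac{\prod_j|\ell|_j!}{\prod_{v\notin\theta}\ell_v!}\;\gamma_\ell'(0).
\end{equation}
The sum is over the relations $\ell$ with $\ell_v\geq0$ for $v\notin\theta$, and, with $\ell_i=\ell_{v_i}$,
\[
\gamma_\ell(y)^{-1}=\Gamma(1+\ell_1+y)\,\Gamma(1+\ell_3+y)\,\Gamma(1+\ell_2-y)\,\Gamma(1+\ell_4-y).
\]
Terms with two or more negative entries vanish. Each $v_i$ spans a ray of $\Sigma$, so after subtracting a linear function, $\omega$ is zero at $v_i$ and positive on the rest of $A$. Hence only finitely many nonzero terms have a given value of $\omega\cdot\ell$. The coefficients of \eqref{correction} as a series in $\lambda$ are therefore Laurent polynomials in $c$, and the expansion is valid on $\bD$.

Where $c^{\ell_\theta}=1$, we may sum over each coset $\ell+\bZ\ell_\theta$ separately. The hypothesis gives $\ell_1+\dots+\ell_4=\sum_{v\notin\theta}\la m,v\ra\ell_v\ge0$. Under this condition Dougall's formula \cite[Thm.~2.8.2]{AAR} states that, locally uniformly in $y$,
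\[
\sum_{n\in\bZ}\gamma_{\ell+n\ell_\theta}(y)=\frac{\Gamma(1+\ell_1+\ell_2+\ell_3+\ell_4)}{\prod_{i\in\{1,3\},\,j\in\{2,4\}}\Gamma(1+\ell_i+\ell_j)} .
\]
The right side does not depend on $y$, so each coset contributes zero to \eqref{correction}.
\end{proof}

\begin{cor}\label{corBK}
Each of the $30241$ smoothed conifolds of Batyrev and Kreuzer has a smooth projective mirror. It is obtained from the Batyrev mirror of the small resolution by a conifold transition with the same number of nodes. If all $k_\theta\ge2$, it is given by the equations of \cite{BK}.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} and Remark \ref{hyp}(ii). The number $k_\theta$ is the lattice length of the edge of $\Delta_1$ dual to $\theta$. If $k_\theta\ge2$, an interior lattice point of that edge can serve as $m$ in Proposition \ref{binomial}.
\end{proof}

\begin{cor}\label{corflag}
Let $F$ be a Fano manifold with a small toric degeneration $\bP_\Sigma$ in the sense of \cite{Bat2}. Let $X\subset F$ be a Calabi-Yau threefold cut out by ample hypersurfaces whose classes specialize to a nef partition of $\bP_\Sigma$ by ample classes. Then $X$ has a smooth projective mirror. If $F$ is a Grassmannian or a partial flag manifold, this mirror is a crepant resolution of the family proposed in \cite{BCKS1,BCKS2}.
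\end{cor}

\begin{proof}
The variety $\bP_\Sigma$ is Gorenstein and terminal, so $\oX$ is nodal, and $X$ is a smoothing of it. Theorem \ref{main} applies by Remark \ref{hyp}(ii).

For flag manifolds we use the description in \cite{BCKS2}. The lattice $N$ has a basis indexed by the dots of a ladder diagram. The set $A$ consists of the vectors ``head minus tail'' of its arrows, with stars counted as zero. The cones in $\Theta$ correspond to the boxes. The initial vertex of a box is a dot, and both arrows leaving it belong to the box. Likewise the final vertex is a dot, and both arrows entering it belong to the box. Let $m$ be $1$ at the initial vertex, $-1$ at the final vertex, and $0$ elsewhere. It satisfies the hypothesis of Proposition \ref{binomial}.
\end{proof}

The hypothesis of Proposition \ref{binomial} cannot be dropped.

\begin{example}\label{counter}
Let $e_1,e_2,e_3$ be the standard basis of $\bZ^3$ and $e_0=-e_1-e_2-e_3$. The rhombic dodecahedron $P=\sum_{i=0}^3[0,e_i]$ is reflexive. It has $14$ vertices, and its $12$ faces are unit parallelograms. In $\bZ^3\oplus\bZ$ put
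\[
v_+=(0,1),\qquad v_-=(e_1,-1),\qquad\nabla_1=\conv\big(P\times\{0\},\,v_+,\,v_-\big).
\]
If a face of $P$ is given by $f=1$, then $f(x)+y=1$ and $f(x)+(f(e_1)-1)y=1$ define the pyramids over it with apex $v_+$ and $v_-$. These pyramids are the facets of $\nabla_1$. So $\nabla_1$ is reflexive, $A$ is its set of vertices, and $\oX$ is nodal, with $\Theta$ indexed by the faces of $P$. The twelve vectors $\ell_\theta$ lie in the $11$-dimensional space of relations among the vertices of $P$, so they are dependent. The symmetric group on $e_0,\dots,e_3$ permutes them transitively up to sign. Hence each lies in the span of the others, and $\oX$ is smoothable.

Let $\theta$ contain $e_1$. We may take $\omega$ constant on $A$, so that the expansion of \eqref{correction} in $\lambda$ is the expansion by $\sum_v\ell_v$. Consider the terms with $\sum_v\ell_v=1$ and $\ell_{v_+}=\ell_{v_-}=1$. Such a relation with a single negative entry says that $(n+1)v$ is the sum of $e_1$ and $n$ vertices other than $v$, for some vertex $v$ of $P$. This forces $n=0$ and $v=e_1$. So there is exactly one such term, namely $\pm b_{v_+}b_{v_-}/b_{e_1}$. Since $b_{v_+}$ is unconstrained on $S_0$, the function $t\cdot\beta_\theta$ does not vanish identically there.

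By \eqref{key} and Proposition \ref{local}, a general member of $S_0$ in $\bD^*$ has fewer than $k$ singular points, contrary to the expectation in \cite[\S3]{BK}. The reason is that for $k_\theta=1$ the local equation may contain terms linear in each of the two coordinates $z_u$, and together these shift the critical value.
\end{example}

\subsection{On intersection spaces}
Let $V$ be a compact threefold with $k$ nodes, and let $V^\circ$ be the complement of open cone neighborhoods of the nodes. Its boundary consists of $k$ copies of $S^2\times S^3$. The intersection space $IV$ of \cite{Ba} is the mapping cone of the inclusion $\bigsqcup S^2\to V^\circ$. Write $b_i(IV)$ for its Betti numbers, and $Ib_i(V)$ for those of the intersection homology of $V$.

\begin{cor}\label{HI}
Let $\oX$ be a hypersurface satisfying Assumption \ref{ass}, smoothable or not. Then the conifold $\oY$ of Theorem \ref{main} satisfies
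\begin{align*}
b_3(I\oY)&=Ib_2(\oX)+Ib_4(\oX)+2,& Ib_3(\oX)&=b_2(I\oY)+b_4(I\oY)+2,\\
b_3(I\oX)&=Ib_2(\oY)+Ib_4(\oY)+2,& Ib_3(\oY)&=b_2(I\oX)+b_4(I\oX)+2.
\end{align*}
\end{cor}

\begin{proof}
Let $V'$ and $V''$ be the closed manifolds obtained from $V^\circ$ by attaching copies of $D^3\times S^3$ and of $S^2\times D^4$, respectively. Then $V''$ is a small resolution, so $Ib_i(V)=b_i(V'')$. Up to homotopy, $V'$ arises from $V^\circ$ by coning off each $S^2$ and attaching $6$-cells, so $b_i(IV)=b_i(V')$ for $i=2,3,4$. If the $k$ three-spheres span a space of dimension $n$ in $H_3(V')$, then the two-spheres span a space of dimension $k-n$ in $H_2(V'')$, and as in Lemma \ref{resolve},
\[
b_2(V'')=b_2(V')+k-n,\qquad b_3(V'')=b_3(V')-2n .
\]
For $V=\oX$ we have $V''=\hX$ and $n=k-\rho$. For $V=\oY$ we have $V'=Y$, and $n=\rho$ by Theorem \ref{main}(a). With $h=h^{1,1}(\hX)$ and $h'=h^{2,1}(\hX)$, this gives
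\[
\begin{array}{c|c|c}
&i=2,4&i=3\\\hline
Ib_i(\oX)&h&2h'+2\\
b_i(I\oY)&h'&2h+2\\
b_i(I\oX)&h-\rho&2(h'+k-\rho)+2\\
Ib_i(\oY)&h'+k-\rho&2(h-\rho)+2
\end{array}
\]
and the four identities follow.
\end{proof}

\end{document}
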